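\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\K{\mathbb K}\def\D{\mathbb D}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cO{\mathcal O}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fc{\mathfrak c}\def\fm{\mathfrak m}
\def\NS{\mathscr S}
\def\e{\varepsilon}
\def\alg{\mathrm{alg}}\def\trans{\mathrm{trans}}
\def\vol{\operatorname{vol}}
\def\norm#1{\Vert #1\Vert}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title[Algebraic points on Noetherian sets]{Algebraic points on Noetherian
sets: a polylogarithmic bound with quadratic exponents}
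\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a set of dimension $m$ defined by Noetherian equations and
inequalities in a bounded convex domain. Binyamini proved an effective
bound $C H^\e$ for the number of algebraic points of fixed degree and
height at most $H$ in the transcendental part of $X$. We show that the
number of such points of degree at most $k$ is at most
\[
  C\,k^{m(m+2)}(\log kH)^{m(m+1)},
\]
where $C$ is computable from the Noetherian parameters. The exponents
depend only on the dimension of $X$, and the coefficients of the equations
are arbitrary real or complex numbers. The exponent of $\log H$ cannot be
taken smaller than $m(m-1)/2$. For complex curves the bound is
$Ck^3(\log kH)^2$, and the exponent $3$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Noetherian class}

We use the terminology of \cite{B1}. Let $\K$ be $\R$ or $\C$, and let
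$\Omega\subset\K^n$ be a bounded convex domain. A \emph{Noetherian chain}
of order $\ell$ and degree $\alpha$ is an analytic map
$\phi:\bar\Omega\to\K^\ell$ such that
\begin{equation}
  \partial\phi_i/\partial x_j=P_{ij}(x,\phi),\qquad
  1\le i\le\ell,\quad 1\le j\le n,
\end{equation}
for polynomials $P_{ij}$ over $\K$ of degree at most $\alpha$. Its
\emph{size} $\NS\ge2$ is a common bound for $|x_j|$ and $|\phi_i|$ on
$\bar\Omega$ and for the moduli of the coefficients of the $P_{ij}$. A
\emph{Noetherian function} of degree $\beta$ is a polynomial of degree
$\beta$ in $x$ and $\phi$.

A \emph{semi-Noetherian set} is a finite union of sets, each given by
finitely many Noetherian equations and inequalities. For $\K=\C$ an
inequality is a condition $F\ne0$. The set has \emph{complexity} $\beta$ if
both the degrees and the number of these conditions are at most $\beta$.
Dimensions of semi-Noetherian sets are taken over $\K$.

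\subsection{Main statement}

As usual, $X^\alg$ is the union of the infinite connected semialgebraic
subsets of $X$, and $X^\trans=X\setminus X^\alg$. The \emph{degree} of an
algebraic point $x$ is $[\Q(x):\Q]$, and its \emph{height} is the largest
absolute multiplicative height of a coordinate. We write $X(k,H)$ for the
set of algebraic points of $X$ of degree at most $k$ and height at most $H$.

\begin{Thm}\label{thm:main}
  Let $X\subset\Omega$ be a semi-Noetherian set of complexity $\beta$ and
  dimension $m$. For all $k\ge1$ and $H\ge3$,
  \begin{equation}
    \#X^\trans(k,H)\le c\,\NS^{2n(\alpha+1)+1}\cdot
    k^{m(m+2)}(\log kH)^{m(m+1)},
  \end{equation}
  where $c$ is a computable function of $n,\ell,\alpha,\beta$.
\end{Thm}

For comparison, \cite[Theorem~1]{B1} bounds $\#X^\trans(1,H)$ by
$\NS^{E}H^\e$, where $E$ is a tower of $4n$ exponentials in
$\beta\e^{1-n}$. In \cite[Theorem~2]{B1}, which treats algebraic points,
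the height of the tower grows with $k$. (There $k$ bounds the degree of
each coordinate. To pass to that convention, replace our $k$ by $k^n$.)

The latter theorem also locates the algebraic points of $X^\alg$, and we
have a counterpart of this as well. For $V\subset\K^n$ let $X(V)$ be the
set of points of $V$ near which $V$ is contained in $X$.

\begin{Thm}\label{thm:blocks}
  In the setting of Theorem~\ref{thm:main} there are pure-dimensional
  algebraic varieties $V_i\subset\C^n$ such that
  \begin{equation}
    X(k,H)\subset\bigcup_i X(V_i\cap\K^n),\qquad
    \sum_i\deg V_i\le c\,\NS^{2n(\alpha+1)+1}
    \big(k^{m+1}(\log kH)^m\big)^n .
  \end{equation}
\end{Thm}

The exponent of $\log H$ in Theorem~\ref{thm:main} is optimal up to a
factor tending to $2$ as $m\to\infty$, and the exponent of $k$ is optimal
for complex curves.

\begin{Prop}\label{prop:lower}
  \begin{enumerate}
  \item For every $m\ge1$ there is a real semi-Noetherian set $X$ of
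    dimension $m$ with $\#X^\trans(1,H)\gg(\log H)^{m(m-1)/2}$.
  \item There is a complex Noetherian curve $X$ for which no estimate
    $\#X^\trans(k,H)\ll k^{3-\e}(\log kH)^a$ with $\e,a>0$ holds.
  \end{enumerate}
\end{Prop}

\subsection{Motivation}

\subsubsection{Polylogarithmic bounds}

Extending the work of Bombieri and Pila \cite{BP}, Pila and Wilkie
\cite{PW} proved the bound $O(H^\e)$ for all sets definable in o-minimal
structures. Wilkie conjectured that a power of $\log H$ suffices in
$\R_{\exp}$. Such a bound was proved by Binyamini and Novikov \cite{BN} for
restricted elementary functions, and by Binyamini, Novikov and Zak
\cite{BNZ} for restricted Pfaffian functions and for $\R_{\exp}$. Both
papers rely on Khovanskii's B\'ezout theorem for Pfaffian functions.

The Noetherian class is of interest because it contains modular functions,
theta functions and periods \cite[\S3]{B1}. For this class Binyamini
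\cite{B3} has proved effective o-minimality, and with it an effective bound
$O(H^\e)$ for all definable sets. In \cite{B2} he obtained bounds
polynomial in $k$ and $\log H$ when the equations are defined over a number
field, but there one must also exclude algebraic sets that come from nearby
solutions of the differential equations. For curves there are related
results, again under arithmetic hypotheses, in \cite{CY,Gas,BHKS}.
Theorem~\ref{thm:main} makes no assumption on the coefficients or on nearby
solutions.

\subsubsection{The size of the exponent}

In \cite{BN,BNZ,B2} the exponent of $\log H$ is not made explicit, and it
is allowed to depend on the number of functions and variables used to
define the set. Already in Pila's theorem on Pfaffian curves \cite{Pi} it
grows with the order of the chain. Our main point is that it can be bounded
in terms of $\dim X$ alone, and that its true order of growth is quadratic.

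For the graph of an arbitrary transcendental holomorphic function over a
compact disc, Surroca \cite{Su} proved the bound $Ck^3(\log H)^2$ along an
unbounded sequence of values of $H$, and showed that it may fail for other
values. The case $m=1$ of Theorem~\ref{thm:main} says that for Noetherian
curves her bound holds for every $H\ge\max(k,3)$.

\subsubsection{What is not proved}

We do not determine the best exponent of $\log H$, and this is likely to be
difficult. If $2^t$ and $3^t$ were both rational for an irrational real
$t$, then the arc $y=x^t$, $1<x<2$, would contain $\gg\log H$ rational
points of height at most $H$. So any exponent below $1$ for curves would
settle this case of the four exponentials conjecture.

As in \cite{B1}, we do not treat projections of semi-Noetherian sets.
Finally, our constant $c$ is computable but we do not estimate it. We claim
no improvement over \cite{B1} in the dependence on $\beta$.

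\subsection{Sketch of the proof}

Take $k=1$, put $h=\log H$, and let $S$ be the part of $X^\trans(1,H)$ in a
small ball. The key claim is that for every irreducible variety $W$ of
positive dimension, some polynomial of degree $O(h^m)$ vanishes on
$S\cap W$ but not on $W$. The degree does not depend on $W$.

\subsubsection{Two Hilbert functions}

Let $N(S,T)$ be the number of linear conditions needed to make a
holomorphic function of norm $1$ smaller than $e^{-T}$ on $S$. Since
$\dim X=m$, we have $N(S,T)\ll T^m$. Suppose that $S\subset W$ and that the
claim fails, and let $\cH$ be the Hilbert function of $W$. The box
principle gives $\cH(D)\ll N(S,CDh)$. We show that the ratio
$N(S,CDh)/\cH(D)$, which is $O(h^m)$ at $D=1$, decays like $1/D$. This is a
contradiction once $D\gg h^m$.

\subsubsection{The decay of the ratio}

We choose equations for $W$ one at a time, with degrees
$\delta_1\le\delta_2\le\cdots$, in the spirit of \cite{CP,Wal}. The first
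$r$ equations define a variety $V$ of dimension $q=n-r$, and $\cH(D)$ grows
at least like $D^q$ between $\delta_r$ and $\delta_{r+1}$. But $S$ also
lies on a transcendental hypersurface $\{F=0\}$ of $V$, where $F$ is an
equation of $X$. So $N$ should grow only like $D^{q-1}$ in this range.

\subsubsection{The role of the differential equations}

The difficulty is that $F$ may be arbitrarily small on $V$, as happens for
$y-x^t$ when $t$ is a Liouville number. We therefore do not bound $F$ from
below. We show instead that its maximum on a component of $V$ is controlled
by a bounded number of its derivatives at any sufficiently general
algebraic point of small height. The points of $S$ are themselves such
points. No B\'ezout theorem for Noetherian functions of large degree is
needed.

\subsubsection{From hypersurfaces to points}

For curves $W$, the claim is a lower bound for a Seshadri constant of $S$.
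It implies that $S$ imposes independent conditions on polynomials of degree
$D=O(h^m)$. An interpolation determinant then gives
$\#S\ll N(S,CDh)\ll h^{m(m+1)}$.

\subsection{Contents of this paper}

In \secref{sec:analytic} we study the function $N(S,T)$. In
\secref{sec:noetherian} we estimate Noetherian functions on algebraic
varieties. In \secref{sec:hypersurfaces} we prove the key claim, and in
\secref{sec:points} we deduce Theorems~\ref{thm:main}
and~\ref{thm:blocks}. The examples of Proposition~\ref{prop:lower} are
given in \secref{sec:examples}.

The letter $C$ denotes computable positive constants, which may change from
one occurrence to the next. We write $B_r$ for the open Euclidean ball of
radius $r$ about $0$ in $\C^n$, put $B=B_1$, and write $\D_r$ for the open
disc of radius $r$ about $0$.

\section{Analytic Hilbert functions}\label{sec:analytic}

In this section constants depend only on $n$ and on the integer $b$ of
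Proposition~\ref{prop:growth}. We fix
\[
  A=4n+2,\qquad r_0=4^{-4A-2}.
\]

\subsection{Definition and first estimates}

Let $\cA$ be the Hilbert space of square integrable holomorphic functions
on $B$, with norm $\norm\cdot$. Note that $|u|\le C\norm u$ on $B_{3/4}$.

\begin{Def}
  For a finite set $S\subset B_{1/4}$ and $T\ge1$, let $N(S,T)$ be the
  least codimension of a closed subspace $E\subset\cA$ such that
  $|u(p)|\le e^{-T}\norm u$ for all $u\in E$ and $p\in S$.
\end{Def}

This function is nondecreasing in $S$ and in $T$, and it is subadditive
under unions.

\begin{Lem}\label{lem:determining}
  Let $N=N(S,T)$. There is a set $Z\subset S$ with $\#Z\le N$ such that for
  every $p\in S$ there are numbers $c_z$ with $|c_z|\le1$ and
  \[
    \Big|u(p)-\sum_{z\in Z}c_zu(z)\Big|\le(N+1)e^{-T}\norm u
    \qquad\text{for all }u\in\cA .
  \]
\end{Lem}

We call such a set $Z$ \emph{$T$-determining} for $S$.

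\begin{proof}
  Let $E$ be a subspace as in the definition. Write the vector representing
  evaluation at $p$ as $k_p+e_p$, with $k_p\in E^\perp$ and $e_p\in E$.
  Then $\norm{e_p}\le e^{-T}$. Among the $k_p$ choose a basis
  $(k_z)_{z\in Z}$ of their span with maximal volume. By Cramer's rule
  $k_p=\sum c_zk_z$ with $|c_z|\le1$. The error is represented by
  $e_p-\sum c_ze_z$.
\end{proof}

The next proof is a trace argument of the kind used to count harmonic
functions of polynomial growth \cite{Li}.

\begin{Prop}\label{prop:volume}
  Let $Y\subset B$ be an analytic set of pure dimension $m$, and let
  $S\subset Y\cap B_{1/4}$. Then $N(S,T)\le C\vol(Y\cap B_{3/4})\,T^m$.
\end{Prop}
\begin{proof}
  For $t\ge16$ put
  \[
    Q(u)=\int_{Y\cap B_{3/4}}|u|^2e^{-t|x|^2},\qquad
    \norm u_*^2=Q(u)+e^{-t/4}\norm u^2 .
  \]
  By the Lelong--Jensen formula \cite[Chapter~III]{De}, a holomorphic
  function $g$ satisfies
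  $|g(x)|^2\le C\rho^{-2m}\int_{Y\cap B(x,\rho)}|g|^2$ for $x\in Y$. Take
  $\rho=t^{-1/2}$ and $g(y)=u(y)\exp(-t\langle y-x,x\rangle-t|x|^2/2)$.
  This gives
  \begin{equation}\label{eq:submean}
    |u(x)|^2e^{-t|x|^2}\le Ct^mQ(u),\qquad x\in Y\cap B_{1/2}.
  \end{equation}
  For $1/2\le|x|<3/4$ the left side is at most $Ce^{-t/4}\norm u^2$. So it
  is at most $Ct^m\norm u_*^2$ on all of $Y\cap B_{3/4}$. Hence the trace
  of $Q$ with respect to $\norm\cdot_*$ is at most
  $Ct^m\vol(Y\cap B_{3/4})$.

  It follows that $Q(u)\le\frac12\norm u_*^2$ on a closed subspace whose
  codimension is at most twice this number. On that subspace
  $Q(u)\le e^{-t/4}\norm u^2$, and \eqref{eq:submean} gives
  $|u(p)|^2\le Ct^me^{-3t/16}\norm u^2$ for $p\in S$. Take $t=CT$.
\end{proof}

In particular, taking $Y=B$, we always have $N(S,T)\le CT^n$.

\subsection{A Schwarz lemma}

A determining set controls plurisubharmonic (psh) functions as well as
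holomorphic ones. The use of $L^2$ estimates for such a purpose goes back
to Bombieri \cite{Bo}. We allow psh functions to be identically $-\infty$.

\begin{Lem}\label{lem:schwarz}
  Let $t\ge C$ and let $Z$ be $t$-determining for $S$. Let $\psi\le0$ be
  psh on $B$, with $\psi\le-t$ on the ball $B(z,e^{-2t})$ for each
  $z\in Z$. Then $\psi\le-t/A$ on $S$.
\end{Lem}
\begin{proof}
  Let $p\in S$ with $\psi(p)>-\infty$. By the Ohsawa--Takegoshi theorem
  \cite{OT} there is a holomorphic function $u$ on $B$ with
  \[
    u(p)=1,\qquad \int_B|u|^2e^{-A\psi}\le M^2:=Ce^{-A\psi(p)} .
  \]
  Then $\norm u\le M$. For $z\in Z$ the mean value inequality gives
  $|u(z)|^2\le Ce^{4nt-At}M^2=Ce^{-2t}M^2$. By
  Lemma~\ref{lem:determining}, $1=|u(p)|\le Ct^ne^{-t}M$. For large $t$
  this implies $e^{-A\psi(p)}\ge e^t$.
\end{proof}

We also use the following gluing construction. Let $c,g$ be psh functions
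on a complex manifold, with $e^c$ and $e^g$ continuous, and let $\chi\le0$
be psh on the open set $U=\{c<g\}$. Define
\begin{equation}\label{eq:glue}
  [\chi;c,g]=\max(\chi+g,c)\ \text{ on }U,\qquad
  [\chi;c,g]=c\ \text{ outside }U .
\end{equation}
This function is psh, because at each boundary point of $U$ the upper limit
of $\chi+g$ is at most $c$.

\subsection{Growth along a hypersurface}

Let $0\le r<n$ and $q=n-r$, and write $x=(x',x'')\in\C^q\times\C^r$. For a
holomorphic map $P:B\to\C^r$ put
\begin{equation}\label{eq:V}
  J=\det(\partial P/\partial x''),\qquad
  V=\{x\in B:P(x)=0,\ J(x)\ne0\}.
\end{equation}
For $r=0$ this means $J=1$ and $V=B$. The set $V$ is a manifold with local
coordinates $x'$. The symbol $\partial^\gamma$ denotes derivatives on $V$
in these coordinates.

\begin{Prop}\label{prop:growth}
  Suppose that $P$ and its derivatives of order at most $2$ are bounded by
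  $1$. Let $F$ be holomorphic on $V$ with $|F|\le1$, and let $b,\tau\ge1$.
  Let $S\subset V\cap B_{r_0}$ be a finite set such that every $p\in S$
  satisfies
  \[
    F(p)=0,\qquad |J(p)|\ge e^{-\tau},\qquad
    \max_{|\gamma|\le b}|\partial^\gamma F(p)|\ge e^{-\tau}.
  \]
  Then $N(S,\lambda\tau)\le C\lambda^{q-1}N(S,C\tau)$ for all
  $\lambda\ge1$.
\end{Prop}
\begin{proof}
  By the quantitative inverse function theorem there are small constants
  $\e_0,\e_1>0$ with the following property. Put $\kappa=\e_0J^2$, and let
  $x\in B_{1/2}$ with $J(x)\ne0$. Then $(x',P)$ is biholomorphic on the
  ball about $x$ of radius $\e_1|J(x)|\le1/4$. Moreover, the image of the
  concentric ball of a quarter of this radius contains the ball of radius
  $|\kappa(x)|\le1$ about the image of $x$.

  This has two consequences. If $x\in V\cap B_{1/2}$, there is a holomorphic
  graph in $V$ through $x$ over the ball of radius $|\kappa(x)|$ about
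  $x'$. We call it the \emph{chart at $x$}. If $x\in B_{1/4}$ and
  $|P(x)|<|\kappa(x)|$, there is a unique point $\pi(x)\in V$ within
  distance $\e_1|J(x)|$ of $x$ with $\pi(x)'=x'$. It lies in $B_{1/2}$ and
  depends holomorphically on $x$.

  \smallskip\noindent\emph{Step 1: sorting the points.}
  Fix finitely many unit vectors in $\C^q$ such that a form of degree at
  most $b$ is determined by its values at them. At each $p\in S$, some
  derivative of $F$ of order at most $b$ in one of these directions has
  modulus at least $e^{-\tau}/C$. Since $N$ is subadditive, we may assume
  that the direction is the same for all $p$. After a unitary change of
  $x'$ it is the direction of $x_q$. Write $x'=(y,x_q)$.

  On $V\cap B_{1/2}$ put $f_i=\kappa^i\partial_q^iF/i!$. In the chart at
  $x$ we have
  \begin{equation}\label{eq:series}
    F(y,x_q+\kappa(x)\zeta)=\sum_{i\ge0}f_i(x)\zeta^i,\qquad|\zeta|<1,
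  \end{equation}
  so $|f_i|\le1$. Multiplying $\tau$ by a constant, we may assume that
  $\tau$ is large, and that $|\kappa(p)|\ge e^{-\tau}$ and
  $\max_{i\le b}|f_i(p)|\ge e^{-\tau}$ on $S$.

  Let $K=8A(b+3)$. Given $p\in S$, start with $\sigma=\tau$ and an index
  $a\le b$ such that $|f_a(p)|\ge e^{-\sigma}$. As long as
  $|f_i(p)|>e^{-K\sigma}$ for some $i<a$, replace $(a,\sigma)$ by
  $(i,K\sigma)$. Since $f_0(p)=0$, this ends with $a\ge1$. There are at
  most $b^2$ possible outcomes, so we may again assume that the outcome is
  the same for all $p$. With $t=K\sigma/2\le C\tau$ we then have
  \begin{equation}\label{eq:gap}
    |\kappa(p)|,\,|f_a(p)|\ge e^{-\sigma},\qquad
    |f_i(p)|\le e^{-2t}\quad(i<a),\qquad p\in S .
  \end{equation}

  \smallskip\noindent\emph{Step 2: the linear conditions.}
  On $V\cap B_{1/2}$ put
  \[
    c_1=\log\max_{i<a}|f_i|,\qquad
    g_1=\log\big(4^{-b-1}|f_a|^{a+1}\big),\qquad U_1=\{c_1<g_1\}.
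  \]
  Let $x\in U_1$. On the circle $|\zeta|=|f_a(x)|/4$, the terms of
  \eqref{eq:series} with $i<a$ add up to at most $\frac13|f_a\zeta^a|$, and
  so do the terms with $i>a$. By Rouch\'e's theorem the series has exactly
  $a$ zeros inside this circle, and it has none on it. The monic polynomial
  with these zeros depends holomorphically on $x\in U_1$.

  For $u\in\cA$, let $\sum_{i<a}u_i(x)\zeta^i$ be the remainder of
  $u|_V(y,x_q+\kappa(x)\zeta)$ on division by this polynomial. Hermite's
  integral formula on $|\zeta|=1/2$ shows that the $u_i$ are holomorphic on
  $U_1$ and that $|u_i|\le C_0\norm u$ for a constant $C_0$. By
  \eqref{eq:gap} we have $S\subset U_1$. For $p\in S$ one of the zeros is
  $\zeta=0$, so $u_0(p)=u(p)$.

  Let $Z$ be $t$-determining for $S$, and let $s=\lceil\lambda\rceil$. Near
  a point $z\in Z$ the $a$ zeros, viewed as points of $V$, depend only on
  $y$. So the remainder, written as a polynomial in the coordinate $x_q$,
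  has $a$ coefficients that are holomorphic functions of $y$ alone. Let $E$
  be the space of those $u$ for which these coefficients vanish to order
  $s$ at every $z\in Z$. Then $E$ is closed, and
  \begin{equation}\label{eq:codim}
    \operatorname{codim}E\le b\,s^{q-1}N(S,t).
  \end{equation}
  For $u\in E$ all the $u_i$ vanish to order $s$ at each $z\in Z$.

  \smallskip\noindent\emph{Step 3: the estimate on $S$.}
  Fix a nonzero $u\in E$, and define on $U_1$ the psh function
  \[
    \chi=\frac1s\log\frac{\max_i|u_i|}{C_0\norm u}\le0 .
  \]
  Let $\psi_1=[\chi;c_1,g_1]\le0$, a psh function on $V\cap B_{1/2}$. On
  $B$ put
  \[
    c_2=\max\Big(\log|P|,\ \frac t{4A}\log_4(4|x|)\Big),\qquad
    g_2=\log|\kappa| .
  \]
  If $c_2(x)<g_2(x)$ then $|x|<1/4$ and $|P(x)|<|\kappa(x)|$, so $\pi(x)$
  is defined. Hence $\psi=[\psi_1\circ\pi;c_2,g_2]$ is psh on $B$, and
  $\psi\le t/(4A)$.

  We check that $\psi\le-t$ on $B(z,e^{-2t})$ for $z\in Z$. In the chart at
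  $z$, the Schwarz lemma gives $|f_i(x)-f_i(z)|\le2e^\sigma|x'-z'|$. By
  \eqref{eq:gap}, the part of the chart where $|x'-z'|<e^{-(b+3)\sigma}$
  therefore lies in $U_1$. On this part the Schwarz lemma for the $u_i$
  gives
  \[
    \chi(x)\le\log|x'-z'|+(b+3)\sigma .
  \]
  So $\chi\le-t$ and $c_1\le-t$ on the part where $|x'-z'|<e^{-2t}$, and
  there $\psi_1\le-t$. The map $\pi$ sends $B(z,e^{-2t})$ into this part of
  the chart. On that ball we also have $|P|\le Ce^{-2t}$ and
  $|x|\le4^{-4A-1}$, so $c_2\le-t$. This proves the assertion.

  Lemma~\ref{lem:schwarz}, applied to $\psi-t/(4A)$, now gives
  $\psi(p)\le-3t/(4A)$ for $p\in S$. On the other hand $c_2(p)<g_2(p)$ and
  $\pi(p)=p$, so by \eqref{eq:gap}
  \[
    \psi(p)\ge\chi(p)+g_1(p)+g_2(p)\ge\chi(p)-(b+3)\sigma
    =\chi(p)-t/(4A).
  \]
  Thus $\chi(p)\le-t/(2A)\le-2\tau$, and
  $|u(p)|\le C_0e^{-2s\tau}\norm u\le e^{-\lambda\tau}\norm u$. Together
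  with \eqref{eq:codim} this proves the proposition.
\end{proof}

\section{Noetherian functions on algebraic varieties}\label{sec:noetherian}

\subsection{Normalized systems}

\begin{Def}
  A \emph{normalized system} consists of $G_1,\ldots,G_n\in\Q[x,w]^L$ and
  $\Phi\in\Q[x,w]$, where $w=(w_1,\ldots,w_L)$, such that all components of
  the $G_j$ are bounded by $1/(10n)$ on $\D_3^{n+L}$. A \emph{function of
  the system} is a function $F(x)=\Phi(x,w(x))$, where $w:B\to\bar\D_1^L$
  is a holomorphic solution of $\partial w/\partial x_j=G_j(x,w)$,
  $j=1,\ldots,n$.
\end{Def}

The rationality of the coefficients is no restriction, because arbitrary
constants can be included among the $w_i$ (see \secref{sec:reduction}). We
fix a normalized system. From now on constants may depend on it, but not on
the solution $w(x)$.

We need two classical facts. Both hold over every field, with bounds
independent of the field.

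\begin{Fact}[Seidenberg \cite{Se}]\label{fact:chain}
  The length of a strictly increasing chain of ideals
  $I_0\subset I_1\subset\cdots$ in a polynomial ring in $L$ variables, with
  $I_j$ generated in degree at most $a(j+1)$, is bounded by a computable
  function of $L$ and $a$.
\end{Fact}

\begin{Fact}[Hermann \cite{He}]\label{fact:hermann}
  If $f$ and the $g_i$ are polynomials of degree at most $a$ in $L$
  variables and $f$ lies in the ideal of the $g_i$, then $f=\sum c_ig_i$
  with $\deg c_i$ bounded by a computable function of $L$ and $a$.
\end{Fact}

\subsection{Main statement}

Let $P_1,\ldots,P_r\in\Z[x]$, with $r<n$, have degrees at most $\delta$ and
coefficients of modulus at most $e^{\delta h}$, where $\delta,h\ge1$.
Define $q$, $J$ and $V$ as in \eqref{eq:V}. Let $Y$ be a $\Q$-irreducible
component of $\{P=0\}$ on which $J$ is not identically zero.

\begin{Thm}\label{thm:doubling}
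  There is a constant $b$, and a polynomial $\Delta\in\Q[x]$ of degree at
  most $C\delta$ not vanishing identically on $Y$, with the following
  property. Let $p\in Y\cap V$ be an algebraic point of degree at most $k$
  and height at most $e^h$ with $\Delta(p)\ne0$. Let $V(p)$ be the
  connected component of $V$ containing $p$. Then every function $F$ of the
  system satisfies
  \begin{equation}
    \sup_{V(p)}|F|\le e^{Ck\delta h}\max_{|\gamma|\le b}
    |\partial^\gamma(F|_V)(p)| .
  \end{equation}
\end{Thm}

The proof uses chains of ideals as in Novikov--Yakovenko \cite{NY}, and
division by the ideal of Taylor coefficients as in Fran\c coise--Yomdin
\cite{FY}. Liouville's inequality at a rational point of a trajectory is
used for a related purpose in \cite{CY,Gas}. In our situation only $p$ is
algebraic, and $w(p)$ is arbitrary.

\begin{Cor}\label{cor:growth}
  Let $S\subset B_{r_0}$ be a finite set of points $p$ as in
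  Theorem~\ref{thm:doubling}. Suppose that a function $F$ of the system
  vanishes on $S$, and that its restriction to $V$ is not identically zero
  near any point of $S$. Then for all $\lambda\ge1$,
  \[
    N(S,\lambda k\delta h)\le C\lambda^{q-1}N(S,Ck\delta h).
  \]
\end{Cor}
\begin{proof}
  On each component of $V$ that meets $S$, divide $F$ by the supremum of
  its modulus. On the other components replace $F$ by $0$. Divide $P$ by
  $e^{C\delta h}$, so that it satisfies the bounds of
  Proposition~\ref{prop:growth}. By Liouville's inequality
  $|J(p)|\ge e^{-Ck\delta h}$ on $S$. So Proposition~\ref{prop:growth}
  applies with $\tau=Ck\delta h$.
\end{proof}

\subsection{A division lemma}

\begin{Lem}\label{lem:division}
  Let $K\subset\C$ be a number field of degree at most $k$. Let
  $g_1,\ldots,g_a\in K[w]$ have degrees at most $a$ and coefficients of
  height at most $e^t$, where $t\ge1$. Let $f$ be holomorphic on $\D_2^L$
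  with $|f|\le1$, and suppose that each germ of $f$ lies in the ideal
  generated by the $g_i$. Then
  \[
    |f|\le e^{Ckt}\max_i|g_i|\quad\text{on }\bar\D_1^L,
  \]
  where $C$ depends only on $L$ and $a$.
\end{Lem}
\begin{proof}
  Fix $w_0\in\bar\D_1^L$. We may assume that $\max_i|g_i(w_0)|$ is nonzero
  and equals $|g_1(w_0)|$. Let $Z\subset\C^L\times\C^a$ be the closure of
  the graph of the rational map $z_i=g_i(w)/g_1(w)$. It is irreducible, of
  dimension $L$ and degree at most $C$. If $f=\sum c_ig_i$ locally, then
  $f=g_1\sum c_iz_i$ on $Z$. So $f/g_1$ extends to a holomorphic function
  $\tilde f$ on the part of $Z$ above $\D_2^L$. We must bound $\tilde f$ at
  the point $\omega_0\in Z$ above $w_0$. All coordinates of $\omega_0$ have
  modulus at most $1$.

  Choose a linear map $\pi:\C^{L+a}\to\C^L$, with integer coefficients at
  most $C$ in modulus, whose center at infinity misses the projective
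  closure of $Z$. This is possible because the Chow form of $Z$ has bounded
  degree. Then each coordinate function on $Z$, and also $g_1$, satisfies a
  monic equation over $\C[\pi]$ of total degree at most $C$. For $g_1$ we
  take such an equation of least degree in $g_1$. Its constant term
  $R(\pi)$ is then nonzero.

  After the substitution $z_i=g_i/g_1$, the coefficients of each equation
  are the unknowns in a linear system over $K$ of bounded size, whose
  entries have height at most $e^{Ct}$. By Cramer's rule we can choose them
  in $K$, of height at most $e^{Ct}$. By Liouville's inequality the nonzero
  ones have modulus between $\Lambda^{-1}$ and $\Lambda:=e^{Ckt}$.

  Let $D$ be a closed disc centered at $\pi(\omega_0)$ in a complex line,
  of radius at most $\eta=\Lambda^{-C_1}$. Let $\Gamma$ be the connected
  component of $Z\cap\pi^{-1}(D)$ that contains $\omega_0$. On $\Gamma$,
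  each coordinate is within $\Lambda^C\eta^{1/C}$ of one of the boundedly
  many roots of its equation over $\pi(\omega_0)$. If $C_1$ is large, each
  coordinate therefore varies by less than $1/2$ on $\Gamma$. So $\tilde f$
  is defined on the compact set $\Gamma$, and the equation for $g_1$ gives
  $|R(\pi)|\le\Lambda^C|g_1|$ there.

  The polynomial $R$ has bounded degree and a coefficient of modulus at
  least $\Lambda^{-1}$. Hence we can choose the line so that the
  restriction of $R$ has a coefficient of modulus at least
  $\Lambda^{-1}/C$. We then choose the radius in $[\eta/2,\eta]$ so that
  $\partial D$ stays at distance $\eta/C$ from the zeros of this
  restriction. This gives $|R|\ge\Lambda^{-C}$ on $\partial D$, and so
  $|\tilde f|\le\Lambda^C$ on $\Gamma\cap\pi^{-1}(\partial D)$. The
  preimage of the line in $Z$ is a curve without isolated points, so the
  maximum principle gives $|\tilde f(\omega_0)|\le\Lambda^C$.
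\end{proof}

\subsection{Proof of Theorem~\ref{thm:doubling}}

Define polynomial vector fields $\xi_1,\ldots,\xi_q$ by
\begin{equation}\label{eq:xi}
  \xi_iQ=\det\frac{\partial(Q,P_1,\ldots,P_r)}{\partial(x_i,x'')}.
\end{equation}
They annihilate the $P_j$, so they are tangent to $Y$. On $V$ we have
$\xi_i=J\partial_i$. Their coefficients are integer polynomials of degree
at most $r\delta$, with coefficients at most $e^{C\delta h}$. For a word
$I=(i_1,\ldots,i_j)$ write $\xi_I=\xi_{i_1}\cdots\xi_{i_j}$ and $|I|=j$.

Let $\nabla_j=\partial/\partial x_j+G_j\cdot\partial/\partial w$, a
derivation of $\Q[x,w]$. Let $\tilde\xi_i$ be obtained from $\xi_i$ by
replacing each $\partial/\partial x_j$ by $\nabla_j$. The $\nabla_j$ need
not commute, so we introduce the smallest ideal $\fc$ that contains all
$[\nabla_i,\nabla_j]w_l$ and is stable under all $\nabla_j$. It depends
only on the system, and we fix generators for it. Its elements vanish on
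the graph of every solution $w(x)$.

\smallskip\noindent\emph{Step 1: the polynomial $\Delta$.}
Consider the ideals of $\Q(Y)[w]$ generated by $\fc$ and the
$\tilde\xi_I\Phi$ with $|I|\le j$, for $j=0,1,\ldots$. The generators have
degree at most $C(j+1)$ in $w$. If two consecutive ideals coincide, they
are stable under the $\tilde\xi_i$ and the chain is constant from there on.
By Fact~\ref{fact:chain} it is constant for $j\ge b$, where $b$ depends
only on the system.

By Fact~\ref{fact:hermann}, expressing the $\tilde\xi_I\Phi$ with $|I|=b+1$
through the generators of the $b$-th ideal amounts to solving linear
systems over $\Q(Y)$ with a common matrix of bounded size. The entries of
this matrix are polynomials in $x$ of degree at most $C\delta$. Let
$\Delta$ be a minor of maximal size that is not identically zero on $Y$.
Then the systems can be solved over $\Q[Y][1/\Delta]$. So the ideal of
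$\Q[Y][1/\Delta][w]$ with the same generators is stable under the
$\tilde\xi_i$.

Now let $p$ be as in the theorem. Let $\mathfrak a\subset\C[w]$ be the
ideal generated by $\fc|_{x=p}$ and the $(\tilde\xi_I\Phi)(p,\cdot)$ with
$|I|\le b$. Evaluating at $p$, we obtain
\begin{equation}\label{eq:bautin}
  (\tilde\xi_I\Phi)(p,\cdot)\in\mathfrak a\qquad\text{for all words }I .
\end{equation}

\smallskip\noindent\emph{Step 2: varying the initial condition.}
For $x\in B$ and $w\in\D_2^L$, integrate the system along the segment from
$p$ to $x$ with initial value $w$. By the bound on the $G_j$ the solution
stays in $\D_3^L$. Let $f(x,w)$ be the value of $\Phi$ at the endpoint.
Then $f$ is holomorphic, $|f|\le C$, and $f(x,w(p))=F(x)$.

The Taylor series of $f(p+z,w)$ in $z$ is
$\sum_j((z\cdot\nabla)^j\Phi)(p,w)/j!$, and the $\nabla_j$ commute modulo
$\fc$. Hence each partial derivative of $f$ in $x$ at $p$ is a polynomial
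in $w$, congruent modulo $\fc|_{x=p}$ to the corresponding
$\nabla$-derivative of $\Phi$. By \eqref{eq:bautin}, all
$(\xi_If)(p,\cdot)$ lie in $\mathfrak a$. Since the $\xi_i$ form a frame on
$V$, all Taylor coefficients of $f|_V$ at $p$ lie in $\mathfrak a$.

Fix $w_1\in\D_2^L$ and $j\ge1$. The class of $f(x,\cdot)$ in the
finite-dimensional space $\cO_{w_1}/(\mathfrak a+\fm_{w_1}^j)$ is a
holomorphic function of $x\in V$. It vanishes to infinite order at $p$, and
hence vanishes on $V(p)$. By Krull's intersection theorem,
$f(x,\cdot)\in\mathfrak a\cO_{w_1}$ for all $x\in V(p)$.

\smallskip\noindent\emph{Step 3: division.}
The number and the degrees of our generators of $\mathfrak a$ are bounded.
Their coefficients lie in $\Q(p)$ and have height at most $e^{C\delta h}$.
At $w(p)$, the generators coming from $\fc$ vanish and the others take the
values $(\xi_IF)(p)$. So Lemma~\ref{lem:division} gives
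\[
  |F(x)|=|f(x,w(p))|\le e^{Ck\delta h}\max_{|I|\le b}|(\xi_IF)(p)|,
  \qquad x\in V(p).
\]
Finally, on $V$ each $\xi_I$ with $|I|\le b$ is a combination of the
$\partial^\gamma$ with $|\gamma|\le b$. The coefficients are fixed
polynomials in $J^{\pm1}$ and the $\xi_{I'}J$ with $|I'|\le b$. At $p$ they
are bounded by $e^{Ck\delta h}$, by Liouville's inequality for $J(p)$. This
completes the proof. \qed

\section{Auxiliary hypersurfaces}\label{sec:hypersurfaces}

\subsection{Main statement}

Fix an integer $m\le n$ and a number $v\ge1$, on which constants may now
also depend. Let $F$ be a function of our normalized system, and let
$k\ge1$ and $h\ge1+\log k$. We call a finite set $S\subset B_{r_0}$
\emph{admissible} if it consists of algebraic points of degree at most $k$
and height at most $e^h$, if $F$ vanishes on it, and if
\begin{equation}\label{eq:admissible}
  N(S,T)\le vT^m\qquad\text{for all }T\ge1 .
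\end{equation}
Subsets of admissible sets are admissible. We put
\[
  d=k(kh)^m .
\]

\begin{Thm}\label{thm:hypersurface}
  Let $W\subset\C^n$ be a $\Q$-irreducible variety of positive dimension,
  with ideal $\fp\subset\Q[x]$, and let $S\subset W$ be admissible. Assume:
  \begin{itemize}
  \item[$(*)$] if $P_1,\ldots,P_r\in\fp$, with $0\le r<n$, have independent
    differentials at a point $p\in S$, then $F$ does not vanish identically
    on the germ of $\{P_1=\dots=P_r=0\}$ at $p$.
  \end{itemize}
  Then some polynomial in $\Q[x]\setminus\fp$ of degree at most $Cd$
  vanishes on $S$. The constant $C$ does not depend on $W$.
\end{Thm}

Let $\cH(D)$ be the dimension of the space of polynomials of degree at most
$D$ modulo $\fp$. We say that a subset of $S$ is \emph{$D$-dense} if every
polynomial in $\Q[x]$ of degree at most $D$ that vanishes on it lies in
$\fp$. Since $\fp$ is prime, removing from a $D$-dense set the zeros of a
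polynomial $Q\notin\fp$ leaves a $(D-\deg Q)$-dense set.

\subsection{Two applications of the box principle}

The first is the usual construction of an auxiliary polynomial, as in
\cite{Su,Wi}.

\begin{Lem}\label{lem:box}
  If $D\ge1$ and $S'\subset S$ is $D$-dense, then
  $\cH(D)\le Ck\,N(S',CkDh)$.
\end{Lem}
\begin{proof}
  Let $T=C_1kDh$, $N=N(S',T)$ and $M=\cH(D)\le e^{nD}$. We may assume that
  $N\le M$. Let $Z$ be $T$-determining for $S'$. Choose $M$ monomials of
  degree at most $D$ that are independent modulo $\fp$. They have at least
  $e^{DhM}$ linear combinations with integer coefficients in $[0,e^{Dh}]$.
  The vectors of values of these combinations on $Z$ lie in at most
  $e^{CTN}$ cubes of side $e^{-T}$.

  Suppose that $DhM>CTN$. Then two of these vectors lie in the same cube.
  The difference $u\notin\fp$ of the corresponding polynomials satisfies
  $|u|\le2e^{-T}$ on $Z$, and so $|u|\le e^{CDh-T}$ on $S'$ by
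  Lemma~\ref{lem:determining}. By Liouville's inequality, a nonzero value
  of $u$ on $S'$ has modulus at least $e^{-CkDh}$. If $C_1$ is large, $u$
  therefore vanishes on $S'$, contrary to density. Hence $DhM\le CTN$.
\end{proof}

The second produces a new equation of $W$ whenever the Hilbert function
grows slowly. We say that $P_1,\ldots,P_r\in\fp$ are \emph{independent} if
some $r\times r$ minor of their Jacobian matrix is not in $\fp$.

\begin{Lem}\label{lem:new-equation}
  Let $P_1,\ldots,P_r\in\fp\cap\Z[x]$ be independent, with degrees at most
  an integer $\delta\ge1$ and coefficients at most $e^{C\delta h}$. Let
  $q=n-r\ge1$. Let $s$ be a positive integer such that $\log(s\delta)\le
  Ch$, the set $S$ is $2s\delta$-dense, and
  \begin{equation}\label{eq:drop}
    \cH(2s\delta)\le\frac{s^q}{2\,q!}\,\cH(\delta).
  \end{equation}
  Then there is a polynomial $P_{r+1}\in\fp\cap\Z[x]$, with degree at most
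  $(n+2)s\delta$ and coefficients at most $e^{Cs\delta h}$, such that
  $P_1,\ldots,P_{r+1}$ are independent.
\end{Lem}
\begin{proof}
  Number the coordinates so that the minor $J$ of \eqref{eq:V} is not in
  $\fp$, and define the $\xi_i$ by \eqref{eq:xi}. Put $D=2s\delta$ and
  \[
    \fq=\{Q\in\Q[x]:\xi_IQ\in\fp\text{ for all }|I|<s\}.
  \]

  We first show that $\fq$ has large codimension. The set
  $W\setminus\{J=0\}$ is Zariski dense in $W$. So it contains $\cH(\delta)$
  points $z$ for which there are complex polynomials $L_z$ of degree at
  most $\delta$, equal to $1$ at $z$ and to $0$ at the other chosen points.
  The polynomials $L_z^s\,(x'-z')^\gamma$ with $|\gamma|<s$ have degree at
  most $D$. Their jets of order $s-1$ along the manifold $\{P=0,J\ne0\}$ at
  the chosen points are linearly independent, while all these jets vanish
  for elements of $\fq$. Thus the codimension of $\fq$ in degree at most
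  $D$ is at least
  \[
    \cH(\delta)\binom{s+q-1}q\ge\cH(\delta)\frac{s^q}{q!}\ge2\cH(D).
  \]

  Choose $\nu=2\cH(D)$ monomials of degree at most $D$ that are independent
  modulo $\fq$. Their rational combinations that vanish on $S$ form a
  subspace of $\Q^\nu$ of codimension $\mu\le\nu/2$. Over $\bar\Q$ it is
  defined by $\mu$ linear forms, namely evaluations at conjugates of points
  of $S$, and each form has height at most $e^{nDh}$. So the subspace has
  height at most $(\sqrt\nu\,e^{nDh})^\mu$. By Siegel's lemma
  \cite[\S\S2.8--2.9]{BG}, a rational subspace of dimension $j$ and height
  $\Theta$ contains a nonzero integer vector with entries at most
  $\Theta^{1/j}$. We obtain a polynomial $Q\in\Z[x]\setminus\fq$ of degree
  at most $D$, with coefficients at most $e^{CDh}$, that vanishes on $S$.
  By density $Q\in\fp$.

  Take a shortest word $(i,I)$ with $\xi_i\xi_IQ\notin\fp$. Its length is
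  less than $s$. Put $P_{r+1}=\xi_IQ\in\fp$. By \eqref{eq:xi},
  $\xi_iP_{r+1}$ is up to sign a Jacobian minor of $P_1,\ldots,P_{r+1}$, so
  these polynomials are independent. Each application of a field $\xi_j$
  raises the degree by at most $r\delta$, and multiplies the sum of the
  moduli of the coefficients by at most $De^{C\delta h}\le e^{C\delta h}$.
  This gives the stated bounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hypersurface}}

Suppose that $S$ is $C_*d$-dense. We derive a contradiction if $C_*$ is
large. None of the constants below depends on $C_*$.

For $r=0,\ldots,n$ we construct integers
$1=\delta_0\le\delta_1\le\dots\le\delta_r\le Cd$, independent polynomials
$P_1,\ldots,P_r\in\fp\cap\Z[x]$, and a set $S_r\subset S$. With
\[
  M_r=\delta_1\cdots\delta_r\cdot\delta_r^{\,n-r}
\]
they will satisfy:
\begin{enumerate}
\item[(a)] $\deg P_i\le\delta_i$, and the coefficients of $P_i$ are at most
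  $e^{C\delta_ih}$;
\item[(b)] $S_r$ is $(C_*-C)d$-dense;
\item[(c)] $\cH(\delta_r)\ge M_r/C$;
\item[(d)] $N(S_r,\lambda kh\delta_r)\le C\lambda^n(kh)^mM_r/\delta_r$ for
  all $\lambda\ge1$.
\end{enumerate}
For $r=n$ the independence of $P_1,\ldots,P_n$ forces $\dim W=0$, which is
the desired contradiction. For $r=0$ we take $S_0=S$, and (d) follows from
\eqref{eq:admissible}.

Assume that the construction has been made for some $r<n$. Put $q=n-r$ and
$\delta=\delta_r$. Number the coordinates so that the minor $J$ is not in
$\fp$. Let $Y$ be the $\Q$-irreducible component of $\{P_1=\dots=P_r=0\}$
that contains $W$. It has dimension $q$ and degree at most
$\delta_1\cdots\delta_r$. Let $\Delta$ be the polynomial given by
Theorem~\ref{thm:doubling}, applied with $Ch$ in place of $h$. In each of
two cases we show that $\cH$ grows slowly.

\smallskip\noindent\emph{Case 1: $\Delta\in\fp$.}
Put $S_{r+1}=S_r$. The variety $W$ lies in $Y\cap\{\Delta=0\}$, which has
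pure dimension $q-1$ and degree at most $C\delta_1\cdots\delta_r\delta$. By
Chardin's theorem \cite{Ch}, the Hilbert function of a variety of pure
dimension $j$ and degree $e$ is at most $e\binom{D+j}j$. Hence
\begin{equation}\label{eq:case1}
  \cH(2s\delta)\le Cs^{q-1}M_r\qquad\text{for all integers }s\ge1 .
\end{equation}
In view of (c), the inequality \eqref{eq:drop} holds for some $s\le C$.

\smallskip\noindent\emph{Case 2: $\Delta\notin\fp$.}
Put $S_{r+1}=S_r\setminus\{J\Delta=0\}$. Since $\deg J\Delta\le Cd$, this
set satisfies (b). By $(*)$, Corollary~\ref{cor:growth} applies to it.
Combined with (d) it gives
\begin{equation}\label{eq:improved}
  N(S_{r+1},\lambda kh\delta)\le C\lambda^{q-1}N(S_r,Ckh\delta)
  \le C\lambda^{q-1}(kh)^mM_r/\delta
\end{equation}
for all $\lambda\ge1$. By Lemma~\ref{lem:box},
\begin{equation}\label{eq:case2}
  \cH(2s\delta)\le C\,\frac d\delta\,s^{q-1}M_r
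  \qquad\text{whenever }2s\delta\le(C_*-C)d .
\end{equation}
In view of (c), the inequality \eqref{eq:drop} holds for some
$s\le Cd/\delta$, provided that $C_*$ is large.

\smallskip
In either case let $s$ be the least positive integer satisfying
\eqref{eq:drop}. Then $s\ge2$ and $s\delta\le Cd$. In particular
$\log(s\delta)\le Ch$, because $h\ge1+\log k$.
Lemma~\ref{lem:new-equation} gives $P_{r+1}$. We put
$\delta_{r+1}=(n+2)s\delta$, so that (a) holds and
\begin{equation}\label{eq:M}
  M_{r+1}=M_r(\delta_{r+1}/\delta)^q .
\end{equation}
By the minimality of $s$,
\[
  \cH(\delta_{r+1})\ge\cH(2(s-1)\delta)>\frac{(s-1)^q}{2\,q!}\cH(\delta)
  \ge M_{r+1}/C,
\]
which is (c).

It remains to check (d). By \eqref{eq:M},
$M_{r+1}/\delta_{r+1}=(M_r/\delta)(\delta_{r+1}/\delta)^{q-1}$. In Case~1
we have $\delta_{r+1}\le C\delta$, so (d) follows from the same statement
for $r$. In Case~2 it follows from \eqref{eq:improved}, with
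$\lambda\delta_{r+1}/\delta$ in place of $\lambda$. This completes the
induction. \qed

\section{Algebraic points on Noetherian sets}\label{sec:points}

\subsection{From hypersurfaces to points}

We keep the notation of \secref{sec:hypersurfaces}. The first half of the
next proof is the standard passage from Seshadri constants to
interpolation, due to Demailly; see \cite[\S5.1]{La}, and \cite{FN} for its
use in transcendence theory.

\begin{Prop}\label{prop:count}
  Let $S$ be admissible. Assume that whenever $P_1,\ldots,P_r\in\Q[x]$,
  with $0\le r<n$, vanish at a point $p\in S$ and have independent
  differentials there, $F$ does not vanish identically on the germ of their
  zero set at $p$. Then
  \[
    \#S\le Ck^{m(m+2)}h^{m(m+1)} .
  \]
\end{Prop}
\begin{proof}
  Let $\tilde S$ be the set of all conjugates of points of $S$, and put
  $\nu=\#\tilde S\le k\,\#S$. Let $D_0\le Cd$ be an integer bounding the
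  degree in Theorem~\ref{thm:hypersurface}. Let $\Gamma$ be an irreducible
  affine curve over $\bar\Q$, and let $W$ be the union of its conjugates.
  Apply the theorem to $S\cap W$. We get a polynomial over $\Q$ of degree
  at most $D_0$ that vanishes on $\tilde S\cap\Gamma$ but not on $\Gamma$.
  By B\'ezout's theorem,
  \begin{equation}\label{eq:seshadri}
    \sum_{p\in\tilde S}\operatorname{mult}_p\Gamma\le D_0\deg\Gamma .
  \end{equation}

  Blow up $\mathbb P^n_{\bar\Q}$ at $\tilde S$. Let $E$ be the exceptional
  divisor and $\mathcal L$ the pullback of a hyperplane. By
  \eqref{eq:seshadri} the divisor $D_0\mathcal L-E$ is nef, since it is
  clearly positive on curves at infinity and on curves in $E$. So
  $n(D_0\mathcal L-E)+\mathcal L$ is nef and big. Its sum with the
  canonical divisor is $n(D_0-1)\mathcal L-E$, and this sum has vanishing
  $H^1$ by the Kawamata--Viehweg theorem \cite[Theorem~4.3.1]{La}. Thus
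  $\tilde S$ imposes independent conditions on polynomials of degree at
  most $D=nD_0$.

  Choose $\nu$ monomials $x^\gamma$ of degree at most $D$ such that
  $\Theta=\det(p^\gamma)_{p\in\tilde S,\gamma}$ is nonzero. Note that
  $\log\nu\le nD$. All conjugates of $\Theta$ equal $\pm\Theta$, so the
  product formula gives $|\Theta|\ge e^{-nDh\nu}$.

  Let $T$ be large, put $N=N(S,T)$, and let $Z$ be $T$-determining for $S$.
  From each row indexed by $S\setminus Z$ subtract the combination of rows
  given by Lemma~\ref{lem:determining}. The entries of the new rows are at
  most $C(N+1)e^{-T}\le e^{-T/2}$. Since $\tilde S$ is a union of Galois
  orbits, $\prod_{p\in\tilde S}\max(1,|p_1|,\ldots,|p_n|)\le e^{nh\nu}$. So
  Hadamard's inequality gives
  \[
    |\Theta|\le\nu^{\nu/2}e^{nDh\nu}e^{-T(\#S-N)/2}.
  \]
  Comparing the two bounds, we get $T(\#S-N)\le C_1kDh\,\#S$ for a large
  constant $C_1$. With $T=2C_1kDh$ this gives
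  $\#S\le2N\le2vT^m\le C(kdh)^m$.
\end{proof}

\subsection{Reduction to a normalized system}\label{sec:reduction}

From now on constants depend only on $n,\ell,\alpha,\beta$. Let $X$ be as
in Theorem~\ref{thm:main}. It is a union of at most $C$ sets defined by
equations and strict inequalities, and it suffices to prove both theorems
for each of them. So we assume that $X$ has dimension at most $m$ and is
open in the zero set of Noetherian functions $F_1,\ldots,F_\beta$ of degree
at most $\beta$.

Let $1/\rho$ be an integer of size $C_1\NS^\alpha$, with $C_1$ large. Cover
$\Omega$ by at most $C\NS^{2n(\alpha+1)}$ balls of radius $r_0\rho$ that
meet $\Omega$. We can take their centers in $\Q^n$ (in $\Q(i)^n$ if
$\K=\C$), with heights at most $\NS^C$. Fix one ball, with center $x_0$,
and use $(x-x_0)/\rho$ as the new coordinate $x$. This at most doubles the
degrees of our points. Their heights become at most $e^h$, with
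\begin{equation}\label{eq:h}
  h=C\log\NS\cdot\log kH .
\end{equation}

In the new coordinate, $y=\phi/(2\NS)$ satisfies a system of degree at most
$\alpha$ with coefficients at most $C/C_1$. Write these coefficients as
$\e\theta_\mu$ with $|\theta_\mu|\le1$, where $\e$ is a small rational
constant. Integrating along segments from a point of $\Omega\cap B_{r_0}$,
we extend $y$ holomorphically to $\D_2^n$, with $|y_i|\le1$. By convexity
the extension agrees with $y$ on $\Omega\cap\D_2^n$, and by analytic
continuation it satisfies the same equations.

Up to a constant factor, a Noetherian function of degree at most $\beta$ is
a polynomial in $(x,y)$ with coefficients $\theta'_\mu$ of modulus at most
$1$. Put $w=(y,\theta,\theta')$, where $\theta$ and $\theta'$ have zero
derivatives, and let $\Phi$ be the general polynomial of degree $\beta$ in
$(x,y)$ with coefficients $\theta'$. This is a normalized system that
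depends only on $n,\ell,\alpha,\beta$. Up to a constant factor, every
linear combination of the $F_i$ is a function of this system.

\begin{Rem}
  Convexity was used only to continue $y$. For a chain analytic near the
  closure of an arbitrary bounded domain, one takes $\rho$ so small that no
  continuation is needed. Both theorems then hold with the same exponents
  of $k$ and $\log kH$, and with a constant that depends also on $\phi$ and
  $\Omega$.
\end{Rem}

\subsection{The dimension of $X$}

To verify \eqref{eq:admissible} we need a bound for Noetherian systems of
bounded degree.

\begin{Fact}[Binyamini \cite{B3}]\label{fact:bezout}
  The number of isolated common zeros of $n$ complex Noetherian functions
  on the unit polydisc in $\C^n$ is bounded by a computable function of
  $n$, the order, degree and size of the chain, and the degrees of the
  functions.
\end{Fact}

For the normalized chains above, the existence of a uniform bound already
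follows from Gabrielov's theorem \cite{Ga}, since these chains lie in an
analytic family with a compact parameter space. So \cite{B3} is needed only
for the computability of $c$.

\begin{Lem}\label{lem:dimension}
  Every finite set $S\subset X\cap B_{r_0}$ satisfies $N(S,T)\le CT^m$.
\end{Lem}
\begin{proof}
  We follow the stratification procedure of \cite{GV}. Let $p\in X$.
  Suppose that we have Noetherian functions $Q_1,\ldots,Q_r$ over $\K$ of
  degree at most $C$, with $0\le r<n-m$, which vanish at $p$ and have a
  nonzero Jacobian minor there. Near $p$ their zero set in $\K^n$ is a
  manifold of dimension greater than $m$. So some $F_i$ does not vanish
  identically on its germ.

  Define vector fields $\xi_j$ from the $Q$'s as in \eqref{eq:xi}. Then
  $\xi_IF_i(p)\ne0$ for some word $I$. The $\xi_j$ are induced by
  derivations of $\K[x,y]$ of bounded degree. By Fact~\ref{fact:chain}, a
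  shortest such word has length at most $C$. Write it as $(j,I')$ and put
  $Q_{r+1}=\xi_{I'}F_i$. Then $Q_1,\ldots,Q_{r+1}$ vanish at $p$ and have a
  nonzero Jacobian minor there.

  We continue until $r=n-m$. At each step there are at most $C$ possible
  choices. Hence $X\cap B$ is covered by at most $C$ analytic sets
  $Y\subset B$ of pure complex dimension $m$, each the closure of the set
  where a tuple $Q_1,\ldots,Q_{n-m}$ vanishes with independent
  differentials.

  By Wirtinger's formula, $\vol Y$ is the sum of the volumes of the
  projections of $Y$ to the coordinate $m$-planes, counted with
  multiplicity. Almost every fiber of such a projection consists of
  isolated solutions of $n$ Noetherian equations of bounded degree. So
  $\vol Y\le C$ by Fact~\ref{fact:bezout}, and the lemma follows from
  Proposition~\ref{prop:volume}.
\end{proof}

\subsection{Proofs of the main theorems}

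\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Work in one ball of the covering, and let $S$ be the part of
  $X^\trans(k,H)$ in this ball. It is finite by Northcott's theorem.

  Let $P_1,\ldots,P_r\in\Q[x]$, with $r<n$, vanish at $p\in S$ with
  independent differentials. Near $p$ their zero set in $\K^n$ is a
  semialgebraic manifold of positive dimension. Since $p\notin X^\alg$,
  some $F_i$ does not vanish identically on its germ. There are only
  countably many such germs, so a generic linear combination $F$ of the
  $F_i$ vanishes identically on none of them.

  By Lemma~\ref{lem:dimension} the set $S$ is admissible, and
  Proposition~\ref{prop:count} gives $\#S\le Ck^{m(m+2)}h^{m(m+1)}$. Now
  sum over the balls, using \eqref{eq:h} and $(\log\NS)^C\le C\NS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
  Work in one ball, and let $S$ be the part of $X(k,H)$ in it. Let $W$ be a
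  $\Q$-irreducible variety of positive dimension, and put
  $S_W=(S\cap W)\setminus X(W\cap\K^n)$. A generic linear combination $F$
  of the $F_i$ is not identically zero on the germ of $W$ at any point of
  $S_W$, so $(*)$ holds. By Theorem~\ref{thm:hypersurface} and B\'ezout's
  theorem, $S_W$ is covered by $\Q$-irreducible varieties of dimension
  $\dim W-1$ and total degree at most $Cd\deg W$.

  Start with $W=\C^n$ and repeat this step for each variety obtained. When
  $\dim W=0$ we have $S\cap W\subset X(W\cap\K^n)$. So $S$ is covered by
  the sets $X(W\cap\K^n)$, where $W$ runs over all the varieties that
  occur. Their degrees add up to at most $Cd^n$. Return to the original
  coordinates and sum over the balls as before.
\end{proof}

\section{Examples}\label{sec:examples}

We prove the two parts of Proposition~\ref{prop:lower}.

\subsection{A linear relation between logarithms}

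The use of skew-symmetric matrices below is classical in the theory of
logarithms of algebraic numbers; see \cite[Chapter~11]{Wa}. Let
$\lambda=(\lambda_0,\ldots,\lambda_m)$ be the logarithms of $m+1$ distinct
primes, and let
\[
  X=\Big\{x\in(1/2,2)^{m+1}:\ \sum_i\lambda_i\log x_i=0\Big\}.
\]
This set has dimension $m$. It is semi-Noetherian for the chain formed by
the functions $\log x_i$ and $1/x_i$.

A semialgebraic arc in $X$ would give an irreducible complex algebraic
curve on which $\sum\lambda_i\,dx_i/x_i=0$. The $\lambda_i$ are linearly
independent over $\Q$. Taking residues, we see that no $x_i$ has a zero or
a pole on the smooth projective model of the curve. So all $x_i$ would be
constant. Thus $X^\trans=X$.

For a skew-symmetric integer matrix $M$, the vector $M\lambda$ is
orthogonal to $\lambda$, and $\exp(M\lambda)$ is a rational point. Distinct
matrices give distinct points. Consider the $(N+1)^{m(m+1)/2}$ such
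matrices whose entries above the diagonal lie in $[0,N]$. The vectors
$M\lambda$ lie in a ball of radius $O(N)$ in the $m$-dimensional space
$\lambda^\perp$. So $\gg N^{m(m-1)/2}$ of them lie in one set of diameter
$1/2$. Subtracting one of the corresponding matrices from all of them, we
get as many rational points of $X$, each of height $e^{O(N)}$. This proves
part~(1).

\subsection{Klein's $j$-invariant}

Let $X\subset\C^2$ be the graph of $j$ over a small disc in the upper half
plane, away from the ramification points. It is Noetherian by
\cite[\S3.1]{B1}, and $X^\trans=X$ because $j$ is transcendental.

The disc contains $\gg N^3$ quadratic points $\tau$ whose primitive
equations have coefficients at most $N$. Their discriminants are $O(N^2)$,
so the corresponding class numbers are $O(N\log N)$. Hence the points
$(\tau,j(\tau))$ have degree $O(N\log N)$. Their logarithmic heights are
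$O_\eta(N^\eta)$ for every $\eta>0$ \cite[Lemma~4.3]{HP}. An estimate as in
part~(2) would therefore give $N^3\ll N^{3-\e/2}$ for all large $N$, which
is false.

\end{document}
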